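\documentclass[12pt,oneside]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\sd}{sd}

\title[Failure of Singer vanishing]{Failure of Singer vanishing for rational homology spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be a flag rational homology sphere. We show that the right-angled Coxeter group of $L$ can have non-zero $\ell^2$-Betti numbers outside the middle degree, already when $\dim L=6$. Thus the Singer conjecture for these groups, recently proved by Choi for homology spheres over $\FF_2$, is false for homology spheres over any field of characteristic different from two. The proof rests on an embedding theorem: for $k\geq 3$, every finite $k$-dimensional complex is a subcomplex of a $2k$-dimensional homology sphere over $\ZZ[1/2]$. As a by-product, we obtain Gorenstein* complexes without the weak Lefschetz property in every characteristic other than two.
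\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to decide whether Singer vanishing holds for the Coxeter groups of rational homology spheres. For a coefficient ring $\Lambda$, a \textit{$\Lambda$-homology $m$-sphere} is a finite $m$-dimensional simplicial complex in which the link of every face $\sigma$, the empty face included, has the $\Lambda$-homology of $S^{m-|\sigma|}$. When $\Lambda$ is a field, these are the Gorenstein* complexes over $\Lambda$. For a flag complex $L$, let $W_L$ be the associated right-angled Coxeter group and let $\beta_i(L)$ be its $i$-th $\ell^2$-Betti number. If $L$ is a $\QQ$-homology $(n-1)$-sphere, then $W_L$ acts properly and cocompactly on a CAT(0) cube complex which is a rational homology $n$-manifold. In this setting the Singer conjecture is the statement
\begin{equation}\label{equation:singer}
\beta_i(L)=0\quad\text{for}\quad 2i\neq n.
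\end{equation}
We show that it is false. Throughout the paper we set $R:=\ZZ[1/2]$.

\begin{theorem}\label{theorem:main}\leavevmode
\begin{enumerate}
\item For every $k\geq 3$ and every $C>0$, there is a flag $R$-homology $2k$-sphere $L$ with
\[ \beta_k(L)=\beta_{k+1}(L)>C. \]
\item For every even $n\geq 14$, there is a flag $R$-homology $(n-1)$-sphere $L$ with
\[ \beta_{n/2-1}(L)=\beta_{n/2+1}(L)\neq 0. \]
\item For every $r\geq 1$, there is a flag $R$-homology $(7r-1)$-sphere $L$ with
\[ \beta_i(L)\neq 0\quad\text{for}\quad 3r\leq i\leq 4r. \]
\end{enumerate}
\end{theorem}

\noindent Davis and Okun \cite{DO} proved (\ref{equation:singer}) for $n\leq 4$, and Choi \cite{Choi} recently proved it for all $n$ when $L$ is an $\FF_2$-homology sphere. An $R$-homology sphere is Gorenstein* over every field of characteristic different from two. So (\ref{equation:singer}) holds for all flag Gorenstein* complexes over a field if and only if that field has characteristic two.

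Two earlier counterexamples are close to ours. Avramidi \cite{Avramidi} constructed closed manifolds with rationally acyclic universal cover and with $\ell^2$-homology outside the middle degree, so the Singer conjecture was known to fail for general rational Poincar\'e duality groups. His examples do not address the Coxeter groups in (\ref{equation:singer}). Avramidi, Okun and Schreve \cite{AOS} disproved the analogue of (\ref{equation:singer}) for mod $p$ homology growth, with $p$ odd and $L$ a genuine sphere. Their method is to find a complex with large homology growth and vanishing van Kampen obstruction, to embed it in $S^6$, and to apply Mayer--Vietoris sequences. We use the same last step. By Choi's theorem, however, the complexes needed for ordinary $\ell^2$-Betti numbers do not embed in the sphere.

Theorem \ref{theorem:main} is deduced from the following result, which says that the van Kampen obstruction disappears once $2$ is inverted in the homology of the links.

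\begin{theorem}\label{theorem:embedding}
Let $k\geq 3$ and let $K$ be a finite simplicial complex of dimension $k$. Then $K$ is a full subcomplex of an $R$-homology $2k$-sphere $L$ such that:
\begin{enumerate}
\item the link in $L$ of every vertex outside $K$ is an $\FF_2$-homology $(2k-1)$-sphere;
\item if $K$ is flag, then so is $L$.
\end{enumerate}
\end{theorem}

The same question about the role of characteristic two arises for Lefschetz properties of face rings, and Theorem \ref{theorem:embedding} answers it as well.

\begin{corollary}\label{corollary:lefschetz}
For every $k\geq 3$, there is an $R$-homology $2k$-sphere $L$ with the following property. Let $F$ be any field of characteristic different from two, and let $A$ be the quotient of the Stanley--Reisner ring $F[L]$ by any linear system of parameters. Then for every $\ell\in A_1$, the map $\ell:A_k\to A_{k+1}$ is neither injective nor surjective.
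\end{corollary}

\noindent For the generic Lefschetz theorem for spheres we refer to \cite{Adiprasito}, and for its proof in characteristic two, which applies to $\FF_2$-homology spheres, to \cite{PP}, \cite{APP} and \cite{KX}. Corollary \ref{corollary:lefschetz} does not affect these results. The preprint \cite{APP} also states a version for pseudomanifolds and cycles in arbitrary characteristic. The corollary shows that in this generality the restriction to characteristic two is necessary.

The proof of Theorem \ref{theorem:embedding} starts from the classical fact that twice the van Kampen cocycle is a coboundary. We use it to attach $k$-spheres at the vertices of $K$ in such a way that the enlarged complex embeds in a connected sum of copies of $S^k\times S^k$, and the attached spheres form a basis of the middle homology over $R$. Collapsing these spheres then leaves $K$ intact and turns the manifold into an $R$-homology sphere.

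\textbf{Outline of the paper.} Section \ref{section:preliminaries} collects what we need about homology spheres, $\ell^2$-Betti numbers and van Kampen cocycles. In Section \ref{section:weak-form}, we explain how to pass from PL embeddings to subcomplexes, and we disprove (\ref{equation:singer}) using an explicit quotient of $S^6$. Section \ref{section:lattices} contains a lemma on lattices, which we use in Section \ref{section:embeddings} to prove Theorem \ref{theorem:embedding}. Theorem \ref{theorem:main} and Corollary \ref{corollary:lefschetz} are proved in Section \ref{section:proof-of-main}.

\section{Preliminaries}\label{section:preliminaries}

All simplicial complexes are finite. We write $[m]$ for the complex consisting of $m$ isolated vertices, $K*L$ for the join, and $L-v$ for the full subcomplex on the vertices other than $v$.

\subsection{Remarks about homology spheres}

By universal coefficients, $L$ is an $R$-homology $m$-sphere if and only if it is an $F$-homology $m$-sphere for every field $F$ of characteristic different from two. Since links compute local homology, this depends only on the space $|L|$. For the same reason, if $K\subset L$ is a subcomplex, then $|L|\setminus|K|$ is an $\FF_2$-homology $m$-manifold if and only if $\lk_L\sigma$ is an $\FF_2$-homology $(m-|\sigma|)$-sphere for every face $\sigma\notin K$.

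We will modify triangulations in two ways.

\begin{remark}\label{remark:relative-subdivision}
For a subcomplex $K\subset L$, the \textit{relative barycentric subdivision} $\sd(L,K)$ is the subdivision of $L$ whose faces are the sets
\begin{equation}\label{equation:faces}
\tau\cup\{\hat\sigma_1,\dots,\hat\sigma_r\},\qquad \tau\in K,\quad \sigma_i\in L\setminus K,\quad \tau\subsetneq\sigma_1\subsetneq\dots\subsetneq\sigma_r,\quad r\geq 0.
\end{equation}
Here $\hat\sigma$ is the barycenter of $\sigma$, and $\tau$ may be empty.
\begin{enumerate}[(a)]
\item $K$ is a full subcomplex of $\sd(L,K)$.
\item If $K$ is flag and is full in $L$, then $\sd(L,K)$ is flag. Indeed, a clique consists of a set $\tau$ of vertices of $K$ together with the barycenters of a chain $\sigma_1\subsetneq\dots\subsetneq\sigma_r$. If $r=0$, then $\tau\in K$ because $K$ is flag. If $r>0$, then $\tau\subset\sigma_1$, so $\tau\in K$ because $K$ is full in $L$.
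\end{enumerate}
\end{remark}

An edge $e=\{v,w\}$ of $L$ satisfies the \textit{link condition} if for every face $\sigma$ disjoint from $e$,
\[ \sigma\cup v\in L\ \text{ and }\ \sigma\cup w\in L\quad\Longrightarrow\quad \sigma\cup e\in L. \]
We write $L/e$ for the simplicial complex obtained by identifying $v$ and $w$ to a single vertex $z$.

\begin{remark}\label{remark:contraction}
Assume that $e$ satisfies the link condition.
\begin{enumerate}[(a)]
\item Let $\sigma$ be a face disjoint from $e$. Then $\lk_{L/e}\sigma$ is the image of $\lk_L\sigma$. If $\sigma\cup e\notin L$, then $\lk_L\sigma$ contains at most one of $v$ and $w$, so the two links are isomorphic. Otherwise $\lk_{L/e}\sigma=(\lk_L\sigma)/e$, and $e$ satisfies the link condition in $\lk_L\sigma$.
\item If $L$ is a homology $m$-sphere over a field $F$, then so is $L/e$ (see \cite[Section 2]{NN}). We recall the argument, since the choice of coefficients matters to us. By (a), applied to the links of $L$, it is enough to compute the homology of $L/e$ and of $\lk z$. The link of $z$ is the union of the $F$-acyclic complexes $(\lk v)-w$ and $(\lk w)-v$, which meet in $\lk e$. Hence it has the homology of $S^{m-1}$. Moreover $\st v\cap\st w=\st e$, so $\st v\cup\st w$ is contractible. Collapsing this subcomplex in $L$ gives the same space as collapsing $\st z$ in $L/e$, so $L\simeq L/e$.
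\end{enumerate}
\end{remark}

\subsection{The \texorpdfstring{$\ell^2$}{l2}-Betti numbers of flag complexes}

The following facts can be found in \cite[Section 7]{DO}.

\begin{remark}\label{remark:l2}
Let $L$ and $L'$ be flag complexes.
\begin{enumerate}[(a)]
\item For a vertex $v$, the Mayer--Vietoris sequence of $L=(L-v)\cup\st v$ gives
\begin{equation}\label{equation:mayer-vietoris}
\beta_i(L-v)\leq\beta_i(\lk_Lv)+\beta_i(L).
\end{equation}
\item We have $\beta_i(L*L')=\sum_{p+q=i}\beta_p(L)\beta_q(L')$.
\item For $m\geq 3$, the only non-zero $\ell^2$-Betti number of $[m]$ is $\beta_1([m])=m/2-1$. By (b), the $(r-1)$-dimensional flag complex $[m]^{*r}$ therefore satisfies
\[ \beta_r([m]^{*r})=(m/2-1)^r. \]
\item If $L$ is a $\QQ$-homology $(n-1)$-sphere, then $\beta_i(L)=\beta_{n-i}(L)$. This is Poincar\'e duality on the Davis complex, whose proof by dual cells uses only the rational homology of the links.
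\end{enumerate}
\end{remark}

The next lemma goes back to \cite{DO}.

\begin{lemma}\label{lemma:subcomplexes}
Let $\Lambda$ be $R$ or a field. Assume that (\ref{equation:singer}) holds for all flag $\Lambda$-homology spheres of dimension at most $n-1$. If $A$ is a full subcomplex of a flag $\Lambda$-homology $(n-1)$-sphere $S$, then $\beta_i(A)=0$ for $2i>n$.
\end{lemma}
\begin{proof}
We use induction on $n$, and then on the number of vertices of $S$ outside $A$. The case $A=S$, which is the only case when $n=0$, holds by assumption. Otherwise write $A=A'-v$ with $A'$ full in $S$. Then $\lk_{A'}v$ is a full subcomplex of the flag $\Lambda$-homology $(n-2)$-sphere $\lk_Sv$. By induction $\beta_i(\lk_{A'}v)=\beta_i(A')=0$, and we conclude by (\ref{equation:mayer-vietoris}).
\end{proof}

Over $\FF_2$, the hypothesis of the lemma is a theorem of Choi. We will use it only in the proof of Theorem \ref{theorem:main}.

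\begin{theorem}[{\cite[Theorem 1.1 and Lemma 4.6]{Choi}}]\label{theorem:choi}
If $S$ is a flag $\FF_2$-homology $(n-1)$-sphere, then $\beta_i(S)=0$ for $2i\neq n$.
\end{theorem}

\subsection{Van Kampen cocycles}

Let $K$ be a $k$-dimensional complex with oriented faces, and put $\varepsilon:=(-1)^k$. We write $\sigma^*$ for the integral cochain dual to a face $\sigma$, and $\delta$ for the coboundary. Two linear forms $\alpha,\beta$ on an abelian group define an $\varepsilon$-symmetric bilinear form
\[ (\alpha\diamond\beta)(c,c'):=\alpha(c)\beta(c')+\varepsilon\,\beta(c)\alpha(c'). \]

Let $M$ be a connected oriented PL $2k$-manifold without boundary. A PL map $f:K\to M$ is \textit{generic} if it is injective except for finitely many transverse double points, all lying in the interiors of $k$-faces. Its \textit{van Kampen cocycle} is the function $\nu_f$ which assigns to each ordered pair $(\sigma,\tau)$ of \textit{disjoint} $k$-faces the intersection number $f(\sigma)\cdot f(\tau)$.

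\begin{remark}\label{remark:van-kampen}
We need three classical facts, due to van Kampen \cite{vK}, Shapiro and Wu. We refer to \cite[Section 2]{FKT} for $M=\RR^{2k}$, and to \cite{Johnson} and \cite{PT} for general $M$. Equalities of cocycles below are meant on disjoint pairs.
\begin{enumerate}[(a)]
\item If $f$ and $f'$ are homotopic generic maps, then $\nu_{f'}-\nu_f$ is an integral linear combination of the forms $\sigma^*\diamond\delta\rho^*$, where $\sigma$ is a $k$-face and $\rho$ is a $(k-1)$-face.
\item Conversely, given $f$, every such combination equals $\nu_{f'}-\nu_f$ for some generic map $f'$ homotopic to $f$. One obtains $f'$ by finger moves of $\sigma$ around $\rho$. (If $\sigma$ meets $\rho$, then $\sigma^*\diamond\delta\rho^*$ vanishes on disjoint pairs and no move is needed.)
\item If $k\geq 3$, $M$ is simply connected and $\nu_f=0$, then $f$ is homotopic to a PL embedding. Here the double points of disjoint faces are removed by the Whitney trick, and the remaining ones by van Kampen's trick. Each of these moves changes $f$ only inside a ball.
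\end{enumerate}
\end{remark}

\section{Proof of a weak form of Theorem \ref{theorem:main}}\label{section:weak-form}

Before turning to the general construction, we give a short disproof of (\ref{equation:singer}) in which the role of the prime two is easy to see. It uses neither Theorem \ref{theorem:choi} nor Remark \ref{remark:van-kampen}.

A PL embedding only exhibits a subdivision of $K$ as a subcomplex, whereas we need $K$ itself. For embeddings in PL manifolds this issue is resolved by Adiprasito and Pat\'akov\'a \cite{AP}. The following lemma adapts their method of edge contractions.

\begin{lemma}\label{lemma:triangulation}
Let $X$ be the polyhedron of an $R$-homology $m$-sphere, and let $K\hookrightarrow X$ be a PL embedding of a simplicial complex. Then $K$ is a full subcomplex of an $R$-homology $m$-sphere $L$, which is flag if $K$ is flag. If the complement of $K$ in $X$ is an $\FF_2$-homology manifold, then we can arrange the same for $|L|\setminus|K|$.
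\end{lemma}
\begin{proof}
Call a complex $K'$ \textit{good} if it is a subcomplex of an $R$-homology $m$-sphere $L$. Under the last hypothesis of the lemma, we also require $|L|\setminus|K'|$ to be an $\FF_2$-homology manifold. Some subdivision of $K$ is good. By the Alexander--Newman theorem \cite[Theorem 4.5]{Lickorish}, PL homeomorphic complexes are related by stellar subdivisions and their inverses. A stellar subdivision of a good complex is good, since we may perform it in $L$. We now treat the inverse move.

Suppose that $K'$ is good and is the stellar subdivision of $K''$ at a face $\eta$ of positive dimension, with new vertex $v$. Choose $w\in\eta$ and put $e=\{v,w\}$, so that $K'/e\cong K''$. The faces of $K'$ containing $v$ are the sets $\gamma\cup v$ with $\gamma\cup\eta\in K''$ and $\eta\not\subset\gamma$. If $\gamma\cup v$ and $\gamma\cup w$ both lie in $K'$, then $\eta\not\subset\gamma\cup w$, and hence $\gamma\cup e\in K'$. So $e$ satisfies the link condition in $K'$.

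After two relative barycentric subdivisions, we may assume that $L=\sd(L_1,K')$ with $K'$ full in $L_1$. We claim that $e$ then satisfies the link condition in $L$. Let $\sigma$ be a face disjoint from $e$, written as in (\ref{equation:faces}), with $\sigma\cup v$ and $\sigma\cup w$ in $L$. If $r=0$, we use the link condition in $K'$. If $r>0$, then $\tau\cup e\subset\sigma_1$, so $\tau\cup e\in K'$ by fullness, and again $\sigma\cup e\in L$.

By Remark \ref{remark:contraction}(b), $L/e$ is an $R$-homology $m$-sphere. It contains $K''$ as a full subcomplex, so every face outside $K''$ contains a vertex $u$ outside $K''$. If $\lk_Lu$ is an $\FF_2$-homology sphere, then so is $\lk_{L/e}u$, by Remark \ref{remark:contraction}. Thus $K''$ is good.

It follows that $K$ is good. Two more relative barycentric subdivisions make $K$ full, and make $L$ flag if $K$ is flag, by Remark \ref{remark:relative-subdivision}.
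\end{proof}

\begin{proposition}\label{proposition:weak-form}
The complex $[3]^{*4}$ is a full subcomplex of a flag $R$-homology $6$-sphere. Consequently, (\ref{equation:singer}) fails for some flag $R$-homology sphere of dimension at most $6$.
\end{proposition}
\begin{proof}
Let $\Gamma\cong(\ZZ/2)^2$ act on $\RR^3\oplus\RR^3\oplus\RR$ by the involutions
\[ (x,y,t)\mapsto(-x,y,-t)\qquad\text{and}\qquad(x,y,t)\mapsto(x,-y,-t). \]
Put $X:=S^6/\Gamma$, with the PL structure coming from the cross-polytope. Both involutions preserve the orientation, and $|\Gamma|$ is invertible in $R$. By the transfer, $X$ has the $R$-homology of $S^6$, and the link $S^5/\Gamma_p$ of the image of any point $p$ has the $R$-homology of $S^5$. So the triangulations of $X$ are $R$-homology spheres.

The equator $\{t=0\}$ is $S^2*S^2$, and its image in $X$ is $\RR P^2*\RR P^2$. Since the graph $K_{3,3}=[3]*[3]$ embeds in $\RR P^2$, we get a PL embedding of $[3]^{*4}$ in $X$. Lemma \ref{lemma:triangulation} gives the first assertion. As $\beta_4([3]^{*4})=1/16$, the second follows from Lemma \ref{lemma:subcomplexes} with $n=7$.
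\end{proof}

\section{Hyperbolic lattices}\label{section:lattices}

In this section and the next, we replace the quotient $S^6/\Gamma$ by a construction that works for an arbitrary complex. We begin with the linear algebra.

Fix $\varepsilon=\pm1$. A lattice with an $\varepsilon$-symmetric form is \textit{hyperbolic} if it is an orthogonal sum of copies of $\left(\begin{smallmatrix}0&1\\ \varepsilon&0\end{smallmatrix}\right)$. For $\varepsilon=(-1)^k$, these are the intersection forms of the connected sums of copies of $S^k\times S^k$.

\begin{lemma}\label{lemma:lattice}
Let $C$ be a finitely generated free abelian group, and let $\mu$ be an integral $\varepsilon$-symmetric form on $C$ such that $\mu(c,c)$ is even for all $c$. Suppose that
\[ 2\mu=\sum_{j=1}^m\alpha_j\diamond\beta_j \]
for some linear forms $\alpha_j,\beta_j:C\to\ZZ$. Then there exist a hyperbolic lattice $H$, a homomorphism $\psi:C\to H$, and elements $x_1,y_1,\dots,x_m,y_m\in H$ such that:
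\begin{enumerate}
\item $\psi(c)\cdot\psi(c')=\mu(c,c')$ for all $c,c'\in C$;
\item $x_j\cdot\psi(c)=\beta_j(c)$ and $y_j\cdot\psi(c)=\varepsilon\alpha_j(c)$ for all $c\in C$;
\item $x_i\cdot x_j=y_i\cdot y_j=0$ and $x_i\cdot y_j=2\delta_{ij}$;
\item the $x_j$ and $y_j$ form a basis of $H\otimes R$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $E$ be the free abelian group on $a_1,b_1,\dots,a_m,b_m$. Give it the $\frac12\ZZ$-valued form with
\[ a_j\cdot b_j=\tfrac12,\qquad b_j\cdot a_j=\tfrac{\varepsilon}{2}, \]
all other products of basis vectors being zero. Define
\[ \psi(c):=\sum_j\bigl(\alpha_j(c)a_j+\beta_j(c)b_j\bigr),\qquad x_j:=2a_j,\qquad y_j:=2b_j. \]
Then (1), (2) and (3) hold in $E$, and (4) holds for every $H$ with $2E\subset H\subset E$. It remains to find such an $H$ which contains $\psi(C)$ and is hyperbolic.

The vector space $E/2E$ carries the non-degenerate alternating form $b(u,u'):=2(u\cdot u')\bmod 2$. If $\varepsilon=1$, then $b$ is the polar form of the split quadratic form
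\[ q(u):=u\cdot u=\sum_js_jt_j \bmod 2,\qquad\text{where } u=\sum_j(s_ja_j+t_jb_j). \]
By (1), the form $b$ vanishes on the image of $\psi(C)$, and so does $q$ when $\varepsilon=1$. By Witt's theorem, this image lies in an $m$-dimensional subspace with the same properties. Let $H\subset E$ be the preimage of that subspace.

The form on $H$ is integral, and it is even if $\varepsilon=1$. The form on $E$ has determinant $\pm4^{-m}$ and $[E:H]=2^m$, so $H$ is unimodular. If $\varepsilon=-1$, it is a unimodular alternating lattice, and if $\varepsilon=1$, it is an even unimodular lattice of signature zero. In both cases it is hyperbolic \cite[Chapters I and II]{MH}.
\end{proof}

\section{Embeddings in homology spheres}\label{section:embeddings}

Throughout this section $k\geq3$, $\varepsilon=(-1)^k$, and $K$ is a $k$-dimensional complex. Choose a generic map $g:K\to\RR^{2k}$. Let $\nu$ be the $\varepsilon$-symmetric form on $C:=C_k(K;\ZZ)$ which equals $\nu_g$ on disjoint pairs of $k$-faces and vanishes on all other pairs. Since its diagonal entries are zero, $\nu(c,c)$ is even for all $c$.

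\begin{lemma}\label{lemma:decomposition}
We can write $-2\nu=\sum_{j=1}^m\alpha_j\diamond\beta_j$ as forms on $C$, and choose vertices $v_1,\dots,v_m$ of $K$, so that for every $j$:
\begin{enumerate}
\item $\alpha_j$ is an integral multiple of $\sigma_j^*$ for some $k$-face $\sigma_j$ containing $v_j$;
\item either $\beta_j=\tau_j^*$ for some $k$-face $\tau_j$ containing $v_j$, or $\beta_j=\delta\rho_j^*$ for some $(k-1)$-face $\rho_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Composing $g$ with a reflection of $\RR^{2k}$ gives a homotopic generic map with cocycle $-\nu_g$. By Remark \ref{remark:van-kampen}(a), there is an integral combination $\Phi$ of forms $\sigma^*\diamond\delta\rho^*$ such that $D:=-2\nu-\Phi$ vanishes on disjoint pairs. The terms of $\Phi$ have the required shape, with $v_j$ any vertex of $\sigma$.

The form $D$ is integral and $\varepsilon$-symmetric. Its diagonal entries are even, and they are zero if $\varepsilon=-1$. Hence, after ordering the $k$-faces, we have
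\[ D=\sum_{\sigma<\tau}D(\sigma,\tau)\,\sigma^*\diamond\tau^*+\sum_\sigma\tfrac12D(\sigma,\sigma)\,\sigma^*\diamond\sigma^*. \]
In each non-zero term the two faces have a common vertex, which we take as $v_j$.
\end{proof}

Apply Lemma \ref{lemma:lattice} to this decomposition, with $\mu=-\nu$. Let $M$ be the connected sum of $m$ copies of $S^k\times S^k$, and identify $H_k(M;\ZZ)$, equipped with its intersection form, with the resulting lattice $H$.

For each $j$, let $S_j$ and $T_j$ be two copies of the boundary of a $(k+1)$-simplex. Glue one vertex of $S_j$ and one vertex of $T_j$ to $v_j\in K$, and call the resulting complex $\widehat K$.

\begin{proposition}\label{proposition:embedding-in-M}
There is a PL embedding $\widehat K\hookrightarrow M$ under which $S_j$ and $T_j$, suitably oriented, represent $x_j$ and $y_j$.
\end{proposition}
\begin{proof}
We first extend $g$ to $\widehat K$ without creating double points. The image $g(K)$ meets a small cube centered at $g(v_j)$ in the cone over a subpolyhedron of its boundary of dimension at most $k-1$. We map each sphere attached at $v_j$ to the boundary of the cone over a small $k$-simplex in the complement of this subpolyhedron, using disjoint simplices for different spheres. From now on we view $g$ as a map into a ball $B\subset M$.

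Choose $k$-faces $s_j$ of $S_j$ and $t_j$ of $T_j$ that contain $v_j$. Extend $\psi$ to $C_k(\widehat K;\ZZ)$ by
\[ \psi(s_j):=x_j,\qquad\psi(t_j):=y_j, \]
and by zero on the other new faces. As $M\setminus B$ is $(k-1)$-connected, each class $\psi(\sigma)$ is represented by a PL map $S^k\to M\setminus B$, and we put these maps in general position. As in \cite{PT}, we join $g(\sigma)$ to its sphere by a thin tube along an arc. Since $1+k<2k$, the arcs can be chosen to miss everything else. We obtain a generic map $f:\widehat K\to M$ with $f_*[c]=\psi(c)$ for every $k$-cycle $c$, and with
\[ \nu_f(\sigma,\tau)=\nu_g(\sigma,\tau)+\psi(\sigma)\cdot\psi(\tau) \]
for all disjoint $k$-faces $\sigma,\tau$ of $\widehat K$.

We now evaluate this expression. The first term vanishes as soon as one of the two faces is new. There are four cases in which the expression can be non-zero.
\begin{itemize}
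\item Both faces lie in $K$. The sum is zero by Lemma \ref{lemma:lattice}(1).
\item Both faces are new. By Lemma \ref{lemma:lattice}(3), the second term vanishes unless the pair is $\{s_j,t_j\}$. These two faces are not disjoint.
\item The pair is $(t_j,\tau)$ with $\tau\in K$. By Lemma \ref{lemma:lattice}(2), we get $\varepsilon\alpha_j(\tau)$. This is zero, because disjointness forces $v_j\notin\tau$.
\item The pair is $(s_j,\tau)$ with $\tau\in K$. We get $\beta_j(\tau)$. If $\beta_j=\tau_j^*$, this is zero for the same reason. Otherwise it equals $\delta\rho_j^*(\tau)$.
\end{itemize}
No new face contains $\rho_j$, so $\delta\rho_j^*$ has the same meaning in $K$ and in $\widehat K$. Therefore, on disjoint pairs,
\[ \nu_f=\sum_j s_j^*\diamond\delta\rho_j^*, \]
where the sum runs over the indices of the second kind in Lemma \ref{lemma:decomposition}(2). By Remark \ref{remark:van-kampen}(b) and (c), the map $f$ is homotopic to a PL embedding. A homotopy does not change the classes of $S_j$ and $T_j$.
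\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:embedding}]
Regard $\widehat K$ as a subpolyhedron of $M$ by Proposition \ref{proposition:embedding-in-M}. For each vertex $v$ of $K$, let $Y_v$ be the union of $v$ and all the spheres $S_j,T_j$ with $v_j=v$. The $Y_v$ are pairwise disjoint wedges of $k$-spheres, and $Y_v\cap K=\{v\}$.

Triangulate $M$ so that $K$ and the $Y_v$ are the polyhedra of subcomplexes, and let $N_v$ be the simplicial neighborhood of $Y_v$ in the second barycentric subdivision. By regular neighborhood theory \cite[Chapter 3]{RS}, the $N_v$ are disjoint compact PL $2k$-manifolds and $N_v$ deformation retracts to $Y_v$. Moreover $N_v\cap K$ is the star of $v$ in the subdivision of $K$, that is, the cone over $\partial N_v\cap K$.

Let $X$ be the polyhedron obtained from $M$ by replacing each $N_v$ with the cone over $\partial N_v$. Coning off $\partial N_v\cap K$, we get a PL embedding $K\hookrightarrow X$ which sends the vertices of $K$ to the cone points. In particular, the complement of $K$ in $X$ is a PL manifold. By Lemma \ref{lemma:triangulation}, it remains to prove that each $\partial N_v$ has the $R$-homology of $S^{2k-1}$, and that $X$ has the $R$-homology of $S^{2k}$. All homology groups below have coefficients in $R$.

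The reduced homology of $N_v$ is concentrated in degree $k$, where it has as a basis the classes of the spheres in $Y_v$. By Lefschetz duality, $H_i(N_v,\partial N_v)\cong H^{2k-i}(N_v)$ vanishes for $i\neq k,2k$. The map
\[ H_k(N_v)\to H_k(N_v,\partial N_v)\cong H^k(N_v) \]
is the adjoint of the intersection form. By Lemma \ref{lemma:lattice}(3), this form is a sum of blocks $\left(\begin{smallmatrix}0&2\\2\varepsilon&0\end{smallmatrix}\right)$, which are invertible over $R$. The exact sequence of the pair now shows that $\partial N_v$ has the homology of $S^{2k-1}$.

Finally, put $N:=\bigsqcup_vN_v$, and let $N'\subset X$ be the union of the cones. By excision, $H_i(X,N')\cong H_i(M,N)$. By Lemma \ref{lemma:lattice}(4), the map $H_k(N)\to H_k(M)$ is an isomorphism. Hence for $i\geq2$ we have
\[ H_i(X)\cong H_i(M,N)\cong\begin{cases}R&\text{if } i=2k,\\0&\text{otherwise.}\end{cases} \]
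The space $X$ is connected. The group $H_1(X)$ is the kernel of $H_1(X,N')\to H_0(N')$. This is also the kernel of $H_1(M,N)\to H_0(N)$, which vanishes because $H_1(M)=0$.
\end{proof}

\section{Proof of Theorem \ref{theorem:main}}\label{section:proof-of-main}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
We start with (1). Let $K=[m]^{*(k+1)}$, where $m\geq3$ is chosen so that $(m/2-1)^{k+1}>C$. Let $L\supset K$ be the flag $R$-homology $2k$-sphere provided by Theorem \ref{theorem:embedding}. Since $K$ is full, deleting the vertices outside $K$ one at a time gives a chain of full subcomplexes
\[ L=L_0\supset L_1\supset\dots\supset L_p=K,\qquad L_{j+1}=L_j-u_j. \]
The link of $u_j$ in $L_j$ is a full subcomplex of $\lk_Lu_j$, which is a flag $\FF_2$-homology $(2k-1)$-sphere. By Theorem \ref{theorem:choi} and Lemma \ref{lemma:subcomplexes}, we have $\beta_{k+1}(\lk_{L_j}u_j)=0$. So (\ref{equation:mayer-vietoris}) gives $\beta_{k+1}(L_{j+1})\leq\beta_{k+1}(L_j)$ for every $j$. Together with Remark \ref{remark:l2}(c) and (d), this yields
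\[ \beta_k(L)=\beta_{k+1}(L)\geq\beta_{k+1}(K)=(m/2-1)^{k+1}>C. \]

For the remaining parts, note that a join of flag $R$-homology spheres is again a flag $R$-homology sphere. Let $L^{(k)}$ denote a complex as in (1). If $n\geq14$ is even, write $n=7+(2k+1)$ with $k\geq3$. By Remark \ref{remark:l2}(b), the $(n-1)$-dimensional complex $L^{(3)}*L^{(k)}$ has non-zero $\ell^2$-Betti numbers in degrees $k+3=n/2-1$ and $k+5=n/2+1$. They are equal by duality, which proves (2). For (3), apply Remark \ref{remark:l2}(b) to the join of $r$ copies of $L^{(3)}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:lefschetz}]
Let $K$ be the $k$-skeleton of the simplex on $2k+3$ vertices, and let $L\supset K$ be given by Theorem \ref{theorem:embedding}. Since $L$ is Gorenstein* over $F$, the algebra $A=F[L]/(\theta_1,\dots,\theta_{2k+1})$ is Gorenstein with socle in degree $2k+1$ \cite[Chapter II]{Stanley}. In particular $\dim A_k=\dim A_{k+1}$, so it suffices to show that $(A/\ell A)_{k+1}\neq0$.

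The algebra $A/\ell A$ surjects onto $F[K]/(\theta_1,\dots,\theta_{2k+1},\ell)$. In degrees at most $k+1$, the ring $F[K]$ agrees with the polynomial ring in $2k+3$ variables. The quotient of that polynomial ring by $2k+2$ linear forms is non-zero in every degree, and in particular in degree $k+1$.
\end{proof}

We close by recording what these examples leave open.

\begin{remark}
Theorem \ref{theorem:main} does not decide (\ref{equation:singer}) for rational homology $(n-1)$-spheres with $n\in\{5,6,8,10,12\}$. For $n=5$ one would like to take $k=2$ in Theorem \ref{theorem:embedding}, but Remark \ref{remark:van-kampen}(c) is false in that case \cite{FKT}.

Our examples also do not contradict the numerical consequences of (\ref{equation:singer}). For each complex in Theorem \ref{theorem:main}, the $\ell^2$-Betti numbers cancel in the Euler characteristic, by Remark \ref{remark:l2}(b) and (d). So we do not settle the conjectures of Charney and Davis \cite{CD} and of Gal \cite{Gal} for flag rational homology spheres, and Corollary \ref{corollary:lefschetz} does not settle the numerical $g$-conjecture for rational homology spheres. What our results show is that, in this generality, these statements cannot be deduced from Singer vanishing or from a Lefschetz element in the face ring.
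\end{remark}

\end{document}
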